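\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\head}[1]{\medskip \noindent {\bf #1 }\nopagebreak}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\dist}{{\rm d}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cN}{{\cal N}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Exponential Density at Many Scales for All Dense Subgroups of Simple Lie Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}
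Let $G$ be a connected Lie group with simple Lie algebra, equipped
with a left invariant Riemannian metric $\dist$. Let $S$ be a finite
subset of $G$ which generates a dense subgroup $\Gamma$. We write
$|\gamma|$ for the word length with respect to $S\cup S^{-1}$, and
$$B_S(n)=\{\gamma\in\Gamma \;:\; |\gamma|\le n\}.$$
The growth of $\Gamma$ counts the points of this ball. We are
concerned with how finely these points fill $G$.

\begin{definition}
Let $C\ge1$. The set $S$ is {\em $C$-dense at $n$} if every $g\in G$
with $\dist(g,1)\le n/C$ lies within distance $e^{-n/C}$ of $B_S(n)$.
\end{definition}
Since $|B_S(n)|\le(2|S|+1)^n$, no rate faster than exponential is
possible. In the other direction, $C$-density at infinitely many $n$
bounds the exponential growth rate of $S$ from below in terms of $C$.

\begin{definition}
The {\em lower logarithmic density} of a set $\cN$ of positive integers is
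$$\liminf_{N\to\infty}\ \frac1{\ln N}\sum_{n\in\cN,\ n\le N}\frac1n .$$
\end{definition}

Eskin, Mozes and Oh \cite{EMO1,EMO2} proved that the growth rate of a
linear group of exponential growth in characteristic $0$ is bounded
away from $1$ independently of the generating set. For groups which
are not virtually solvable, E.~Breuillard \cite{Br1,Br2} obtained a
bound depending only on the dimension. It is a long-standing question
whether this growth always produces exponential density in $G$. In the
language of quantum computing, the question is whether the exponent in
the Solovay--Kitaev theorem \cite{Ki} is $1$ for every universal set
of gates. For compact $G$ this would follow, by \cite{HRC}, from the
conjecture that all dense subgroups have a spectral gap.

The answer is affirmative for generators with algebraic entries, by
work of J.~Bourgain and A.~Gamburd \cite{BG}, Y.~Benoist and
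N.~de~Saxc\'e \cite{BS}, and R.~Boutonnet, A.~Ioana and A.~Salehi
Golsefidy \cite{BIS}. The constants there depend on the generators.
The proofs use a Diophantine inequality, namely that distinct points
of $B_S(n)$ are at least $e^{-O(n)}$ apart, and this fails for a
topologically generic $S$ (see \cite{GJS}). For general $G$ and $S$
the best bound in the literature that we know of is due to
G.~Kuperberg \cite{Ku}: precision $\delta$ is reached by words of
length $O((\log 1/\delta)^\alpha)$ for every
$\alpha>\log_\phi2=1.4404\ldots$, where $\phi$ is the golden ratio.

We prove that every $S$ attains the optimal rate at a positive
proportion of scales, with no arithmetic or Diophantine hypothesis,
and that in a compact group it does so uniformly.

\begin{theorem}
\label{theorem:main}
There is $\delta_G>0$, depending only on $G$, with the following
property. For every finite set $S$ generating a dense subgroup of $G$
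there is $C$ such that the set of $n$ at which $S$ is $C$-dense has
lower logarithmic density at least $\delta_G$. If $G$ is compact,
then $C$ can be chosen independently of $S$.
\end{theorem}

In particular one has a non-commutative analogue of Chebyshev's
theorem on inhomogeneous approximation by the multiples of an
arbitrary irrational number:
\begin{corollary}
\label{cor:chebyshev}
Let $G$ be compact. There is $c=c(G)>0$ such that for every finite
$S$ generating a dense subgroup $\Gamma$, and every $g\in G$, the
inequality $\dist(\gamma,g)\le e^{-c|\gamma|}$ has infinitely many
solutions $\gamma\in\Gamma$.
\end{corollary}

The theorem also improves the exponent at all scales. The {\em order}
of a non-trivial word $w$ is the order of vanishing at the origin of
$\log w(\exp X_1,\dots,\exp X_k)$, where the $X_i$ lie in the Lie
algebra of $G$. Let $\nu_G$ be the infimum of those $\nu\ge1$ for
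which there are words of arbitrarily large order $p$ and length at
most $p^\nu$. Words found by A.~Elkasapy \cite{El}, after joint work
with A.~Thom \cite{ET}, show that $\nu_G\le\log_\phi 2$. This is the
source of the exponent in \cite{Ku}. (For related recent work on
$SO(3)$ see \cite{Ye}.)
\begin{corollary}
\label{cor:exponent}
Let $S$ be a finite set generating a dense subgroup of $G$, and let
$\alpha>1+(1-\delta_G)(\nu_G-1)$. For $0<\delta<1/2$, every $g\in G$
is within $\delta$ of a word of length
$O((\log1/\delta)^\alpha+\dist(g,1))$. In particular this holds for
some $\alpha<\log_\phi2$ depending only on $G$.
\end{corollary}

We do not prove $C$-density at all large $n$, and our method gives
neither a spectral gap nor an efficient algorithm. The situation may
be compared with that of finite groups of Lie type, where logarithmic
diameter for all generating sets is known for most primes
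\cite{BrG,BB}, but not for all of them.

\section{Basic Observations}
Let $\fg$ be the Lie algebra of $G$ and $r=\dim\fg$. We rely on three
known theorems. The first is a weak form of \cite[Theorem~1.2]{Ku}.

\begin{theorem}[Solovay--Kitaev, Kuperberg]
\label{theorem:SK}
For $s\ge1$, every $g\in G$ is within $2^{-s}$ of a word of length
$O(s^{3/2}+\dist(g,1))$, the implied constant depending on $S$.
\end{theorem}

The second is a quantitative form of uniform exponential growth, the
``weak diophantine condition'' of \cite[Corollary~1.9]{Br2}.

\begin{theorem}[Breuillard]
\label{theorem:Br}
There are $N_0$ and $\epsilon_1>0$, depending only on $r$, such that
the following holds. Let $F\subset GL_r(\CC)$ be a finite symmetric
set containing $1$ and generating a group which is not virtually
solvable. For every $\delta>0$ which is small enough in terms of $F$,
there are $a,b\in F^{N_0}$ such that $w(a,b)$ is at distance at least
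$\delta$ from $1$ for all non-trivial reduced words $w$ of length at
most $(\ln1/\delta)^{\epsilon_1}$.
\end{theorem}

The third is the sum-product theorem \cite[Theorem~1.1]{HS}, in the
case of the adjoint representation and a single vector.

\begin{theorem}[He--de Saxc\'e]
\label{theorem:HS}
There is a neighborhood $U_0$ of $1$ in $G$ such that for all
$\epsilon_0,\kappa>0$ there are $k$ and $\epsilon_2>0$ for which the
following holds when $\delta$ is small enough. Let $A\subset U_0$.
Suppose that for each $\rho\ge\delta$ at least
$\delta^{\epsilon_2}\rho^{-\kappa}$ balls of radius $\rho$ are needed
to cover $A$, and that for each proper closed connected subgroup of
$G$ some point of $A$ is at distance more than $\delta^{\epsilon_2}$
from it. Let $W\in\fg$ satisfy $\delta^{\epsilon_2}<\|W\|<1$. Then
every vector of norm less than $\delta^{\epsilon_0}$ is within
$\delta$ of a sum of at most $k$ terms $\pm\Ad(g)W$, where each $g$
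is a product of at most $k$ elements of $A$.
\end{theorem}

\head{Depth.}
Fix a Euclidean norm on $\fg$ and put $U=\{\exp X:\|X\|\le1\}$.
Rescaling the norm does not affect Theorem~\ref{theorem:HS}, so we
may assume that $U\subset U_0$, and that $\log$ and $\Ad$ are smooth
bi-Lipschitz embeddings of a neighborhood of $U$. An element
$g\in U\setminus\{1\}$ has {\em depth} $t\in\{0,1,2,\dots\}$ if
$2^{-t-1}<\|\log g\|\le2^{-t}$. Logarithms of numbers are to base $2$.
We write $B(n)=B_S(n)$, allow $n$ to be real, and define:
\begin{itemize}
\item $D(n)$ is the set of depths of elements of $B(n)$;
\item $H(n,s)$ is the logarithm of the largest cardinality of a
$2^{-s}$-separated subset of $B(n)\cap U$;
\item $L(s)$ is the least $n$ such that every point of $U$ is within
$2^{-s}$ of $B(n)$.
\end{itemize}
Our aim is to show that $L(s)=O(s)$ for many $s$. An inclusion
$[0,\ell]\subset D(n)$ refers to the integers in the interval. Every
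depth occurs in $\Gamma$, since $\Gamma$ is dense. As $r\ge3$, there
is $\tau_0=\tau_0(G)$ such that if $\ell\ge\tau_0$ and
$L(\ell)\le n$, then
\begin{equation}
\label{eq:net}
[0,\ell/2]\subset D(n),\qquad H(n,\tau)\ge\min(\tau,\ell)\quad
\text{for all }\tau\ge\tau_0 .
\end{equation}

The next lemma is the only place where the growth of $\Gamma$ is used.

\begin{lemma}
\label{lemma:source}
There are a positive integer $C_0=C_0(G)$ and $0<\eta<1$ such that
for all sufficiently large $m$ there is $R\in D(m)$ with
$$\eta m\le R\le m^{C_0},\qquad H(m,2R)\ge\eta m .$$
If $G$ is compact, then $\eta$ depends only on $G$.
\end{lemma}

\head{Proof.}
We first choose a finite symmetric set $F\subset\Gamma$ containing
$1$ such that $\Ad(F)$ does not generate a virtually solvable group.
For compact $G$ take $F=B(1)$. Otherwise we take $F$ inside the ball
of a small radius $\rho$ about $1$. This is possible for the
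following reason. A virtually solvable subgroup of $GL_r(\CC)$ has a
solvable subgroup whose index and derived length are bounded in terms
of $r$ (see \cite{We}), so all such groups satisfy a common law. The
group $\Ad(G)$ contains a non-abelian free group, so by analyticity
the law fails on a dense open set of tuples.

Let $F\subset B(f)$ and $k=\lfloor m/(2N_0f)\rfloor$. Apply
Theorem~\ref{theorem:Br} to $\Ad(F)$ with
$\delta=\exp(-(2k)^{1/\epsilon_1})$, lift $a$ and $b$ to $F^{N_0}$,
and consider the $2^k$ positive words of length $k$ in them. For two
distinct such words $w,w'$ we have $w^{-1}w'\in B(m)$, and
$\Ad(w^{-1}w')$ is at distance at least $\delta$ from $1$.

Let $V$ be a symmetric neighborhood of $1$ with $V^2\subset U$. A
ball of radius $t$ in $G$ is covered by $2^{O(t+1)}$ left translates
of $V$. Hence, if $G$ is compact or $\rho$ is small enough, one
translate contains at least $2^{k/2}$ of our words. Multiplying these
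on the left by the inverse of one of them, we get a set
$A\subset B(m)\cap U$ with $|A|\ge2^{k/2}$ and
$A^{-1}A\subset B(m)\cap U$. Let $R$ be the largest depth of a
non-trivial element of $A^{-1}A$. Then $R\le m^{C_0}$ for large $m$,
provided $C_0>1/\epsilon_1$. The set $A$ is $c2^{-R}$-separated with
$c=c(G)>0$, so comparing volumes gives $k/2\le rR+O(1)$. The lemma
follows with $\eta=1/(7rN_0f)$.
\qed\medskip

\head{Notation and terminology.}
We fix two parameters $\nu>\nu_G$ and $0<\epsilon<1/4$. A quantity is
called ``bounded'' if it is bounded in terms of $G$, $\eta$, $\nu$ and
$\epsilon$. From now on $C$ denotes a bounded constant, and $c$ the
reciprocal of one; both may change from line to line. We write
$x\prec y$ for $x\le Cy$. The word ``large'' means larger than a
threshold which may depend on $S$ as well. For compact $G$, bounded
constants are thus independent of $S$.
\medskip

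Lemma~\ref{lemma:source} is unsatisfactory when $R$ is much larger
than $m$, since the points it provides may then be very crowded. But
in that case it also provides a short word of great depth, and we
shall use this word to spread the points out. The tools are the
following two statements, which are proved in \S\ref{sec:words}.

\begin{lemma}
\label{lemma:depths}
Let $n$ be large and $J\ge1$.
\begin{itemize}
\item[{\rm (D1)}] $D(n)+D(n)\subset D(Cn)$.
\item[{\rm (D2)}] If $\ell$ is large and $[0,\ell]\subset D(n)$, then
$[0,J\ell]\subset D(CJ^\nu n)$.
\item[{\rm (D3)}] If $R\in D(n)$ is large, then $D(CJ^\nu n)$ meets
$(s-R,s]$ for every $s\in[0,JR]$.
\end{itemize}
\end{lemma}

\begin{proposition}
\label{prop:spread}
There are bounded $C_1\ge1$ and $\kappa\in(0,1/C_1]$, with $1/\kappa$
bounded, such that the following holds. Let $M(\tau)$ be the least
$n'$ with $H(n',\tau)\ge\kappa\tau$. Let $s$ be large,
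$(\log s)^3\le h\le s$, $n\ge(\log s)^3$ and $\lambda\ge0$. Suppose
that $H(n,s)\ge h$, and that
\begin{equation}
\label{eq:supply}
|D(n+\lambda N)\cap[0,s]|\ge N/4\qquad\text{for all }N\in[h,s].
\end{equation}
Then
$$M(C_1s)\prec s\left(\frac nh+\lambda\Bigl(\frac sh\Bigr)^{\epsilon}\right).$$
\end{proposition}

We keep this meaning of $C_1$, $\kappa$ and $M$. As in \cite{BG}, a
sum-product theorem turns separation into density.

\begin{lemma}
\label{lemma:window}
Let $s$ be large. If $[0,s]\subset D(n)$ and $M(\tau)\le n$ for all
$\tau\in[\tau_0,s]$, then $L(3s/2)\le L(s)+Cn$.
\end{lemma}

\head{Proof.}
Put $t=\lfloor5s/6\rfloor$ and $\delta=2^{-t}$. Take $v\in B(n)$ of
depth $t$ and write $\log v=2\delta W$, so that $1/4<\|W\|\le1/2$. We
apply Theorem~\ref{theorem:HS} to $A=B(n)\cap U$ with
$\epsilon_0=1/10$. The hypothesis on $M$ gives the required covering
numbers. Some finite subset of $\Gamma\cap U$ acts irreducibly on
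$\fg$, and it lies in $A$ because $s$, and hence $n$, is large. By
compactness of Grassmannians, every small perturbation of this subset
acts irreducibly, while a proper closed connected subgroup does not.
This gives the hypothesis on subgroups.

A product of at most $k$ elements $gv^{\pm1}g^{-1}$, with $g$ as in
the theorem, lies in $B(Cn)$ and has logarithm
$2\delta\sum\pm\Ad(g)W+O(\delta^2)$. Hence every $\exp X$ with
$\|X\|\le\delta^{11/10}$ is within $C\delta^2$ of $B(Cn)$. In
particular every point within $2^{-s}$ of $1$ is within $2^{-3s/2}$
of $B(Cn)$. The lemma follows by left invariance.
\qed

\section{The steps of the proof}
Call a triple $(\ell,m,\Lambda)$ {\em admissible} if $\ell$ is large,
$m^{1/2}\le\ell\le m^{2C_0}$, $\Lambda\ge1$, and
$$[0,\ell]\subset D(m),\qquad L(\ell)\le\Lambda\ell .$$
We always write $u=\ell/m$. We want $\Lambda$ to be bounded. We shall
pass from one admissible triple to the next in such a way that
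$\Lambda$ can increase only when $u$ increases by much more, while a
large value of $u$ prevents any increase of $\Lambda$.

\head{Step 1.}
Let $(\ell,m,\Lambda)$ be admissible, and let $s\ge\ell$ satisfy
$(\log s)^3\le\ell$. We claim that
\begin{equation}
\label{eq:relative}
L(s)+\max_{\tau_0\le\tau\le s}M(\tau)\prec
s\left(\Lambda+u^{-1}(s/\ell)^{\nu-1+\epsilon}\right).
\end{equation}

For $\tau\le C_1\ell$ we have $M(\tau)\le\Lambda\ell$ by
(\ref{eq:net}). For larger $\tau$ apply Proposition~\ref{prop:spread}
at the scale $\tau/C_1$, with $n=\Lambda\ell$ and $h=\ell$. By (D2),
condition (\ref{eq:supply}) holds with
$\lambda=Cu^{-1}(s/\ell)^{\nu-1}$. This gives the bound on $M$. Also
$[0,s]\subset D(\lambda s)$. Now apply Lemma~\ref{lemma:window} at
each of the scales $(3/2)^i\ell<s$ and sum the geometric series. This
gives the bound on $L$.
\medskip

In Steps 2, 3 and 4 we take $\nu=3/2$ and $\epsilon=1/(200C_0)$.

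\head{Step 2.}
Let $(\ell,m,\Lambda)$ be admissible, and suppose that $D(m)$ also
contains a depth $R=J\ell$ with $J\ge2$. We claim that
\begin{equation}
\label{eq:square}
[0,J^2\ell]\subset D(CJ^{3/2}m),
\end{equation}
and that for $2R\le s\le J^2\ell$ and $1\le N\le s$,
\begin{equation}
\label{eq:two:scales}
|D(m+\lambda N)\cap[0,s]|\ge N/4,\qquad\text{where }
\lambda=Cu^{-1}\left(1+J^{3/2}\ell/s\right).
\end{equation}
The gain in (\ref{eq:square}), where the range of depths grows faster
than the length, is the point of the argument. It is here that we
need $\nu_G<2$.
\medskip

By (D2) and (D3), every integer in $[0,JR]$ is a sum of two elements
of $D(CJ^{3/2}m)$. So (\ref{eq:square}) follows from (D1).

More generally, let $j\ge1$ and $1\le k\le J$. Applying (D3) at the
points $0,2R,4R,\dots$ of $[0,jR]$, we find at least $j/2$ elements
of $D(Cj^{3/2}m)\cap[0,jR]$ at mutual distances greater than $R$.
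Adding $[0,k\ell]$ to them by (D2) and (D1), we obtain
\begin{equation}
\label{eq:jk}
\bigl|D\bigl(C(j^{3/2}+k^{3/2})m\bigr)\cap[0,2jR]\bigr|\ge jk\ell/2 .
\end{equation}
If $N\le\ell$, then (\ref{eq:two:scales}) is clear. Otherwise take
$$j=\min\bigl(s/(2R),\sqrt{N/\ell}\,\bigr),\qquad k=\min\bigl(J,N/(j\ell)\bigr).$$
Since $N/(j\ell)=\max(2JN/s,\sqrt{N/\ell}\,)$ lies in $[1,2J]$, we
have $k\ge1$ and $jk\ell\ge N/2$. Moreover $2jR\le s$ and
$j^{3/2}+k^{3/2}\prec N/\ell+J^{3/2}N/s$. Thus (\ref{eq:jk}) implies
(\ref{eq:two:scales}).

\head{Step 3.}
We claim that there are bounded constants $J_0,\Lambda_0\ge2$ with
the following property. Let $(\ell,m,\Lambda)$ be admissible, let $R$
be given by Lemma~\ref{lemma:source}, and put
$$J=\max(R/\ell,J_0),\qquad \ell'=J^2\ell,\qquad
\sigma=J^{2\epsilon}\max(u^{-1},u^{-1/2}).$$
Then $(\ell',m',\Lambda')$ is admissible, where
\begin{itemize}
\item[(I)] if $R\ge J_0\ell$, then $m'=J^{5/3}m$ and
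$\Lambda'=\max(\Lambda J^{-1/2},\Lambda_0,\Lambda_0\sigma)$;
\item[(II)] if $R<J_0\ell$, then $m'=J^4m$ and
$\Lambda'=\max(\Lambda J^{-1/2},\Lambda_0)$.
\end{itemize}

The implied constants in the proof do not depend on $J_0$ or
$\Lambda_0$. The inequalities $m'^{1/2}\le\ell'\le m'^{2C_0}$ are
immediate; in case (I) use $\ell'\le R^2\le m^{2C_0}$. For $J_0$
large enough, $[0,\ell']\subset D(m')$ follows from (\ref{eq:square})
in case (I) and from (D2) in case (II). It remains to bound
$L(\ell')$.

All scales below are at most a bounded multiple of
$J_0^2m^{2C_0}$, and $m\le\ell^2$. So the conditions involving
$(\log s)^3$ in Step~1 and Proposition~\ref{prop:spread} are
satisfied. By Step~1,
\begin{equation}
\label{eq:low}
M(\tau)\prec J\ell\Lambda+J^{3/2+\epsilon}\ell/u\qquad
\text{for }\tau_0\le\tau\le2C_1J\ell .
\end{equation}
For $2C_1J\ell<\tau\le\ell'$ we apply Proposition~\ref{prop:spread}
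with $s=\tau/C_1$, $n=m$ and $h=\eta m$. This is legitimate by
Lemma~\ref{lemma:source}, because $s\ge2R\ge h$. Note that
$(s/h)^\epsilon\prec(J^2u)^\epsilon$.

In case (I), take $\lambda$ from (\ref{eq:two:scales}). We get
$M(\tau)\prec\tau+\sigma(\tau+J^{3/2}\ell)$. Together with
(\ref{eq:low}) and (\ref{eq:square}), this shows that at any scale
$s\in[\ell,\ell']$ the hypotheses of Lemma~\ref{lemma:window} hold
with
$$n\prec J\ell\Lambda+(1+\sigma)s+\sigma J^{3/2}\ell .$$
Summing over the $O(\log J)$ scales $s=(3/2)^i\ell<\ell'$ gives
$$L(\ell')/\ell'\prec\Lambda J^{-1}\log J+1+\sigma .$$

In case (II) we have $\eta m\le R<J_0\ell$, that is,
\begin{equation}
\label{eq:u:lower}
u>\eta/J_0 .
\end{equation}
By (D2) we may take $\lambda=CJ/u$, and $[0,\ell']\subset D(CJ^3m)$.
Using (\ref{eq:low}) and (\ref{eq:u:lower}), we see that
Lemma~\ref{lemma:window} applies at every scale in $[\ell,\ell']$
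with $n\prec J\ell\Lambda+J^3\ell'$. Hence
$$L(\ell')/\ell'\prec\Lambda J^{-1}\log J+J_0^4 .$$
In both cases the claim follows on choosing first $J_0$ and then
$\Lambda_0$ large enough.

\head{Step 4.}
By Theorem~\ref{theorem:SK} and (\ref{eq:net}), the triple
$(\ell,\ell^2,\ell)$ is admissible for large $\ell$. Starting from
it, we iterate Step~3, and write $\ell_i,u_i,J_i$ ($i\ge1$) for the
successive values. Put $u_0=\eta J_0^{-3}$. Case (I) multiplies $u$
by $J^{1/3}$. Case (II) divides it by $J_0^2$ and, by
(\ref{eq:u:lower}), leaves it above $u_0$. Discarding finitely many
terms, we may therefore assume that $u_i\ge u_0$ for all $i$. Set
$$x_i=\log\ell_i,\qquad y_i=\log(u_i/u_0)\ge0,\qquad j_i=\log J_i,
\qquad j_0=\log J_0 .$$
Now $\sigma\le u_0^{-1}J^{2\epsilon}(u/u_0)^{-1/2}$, and a triple
remains admissible when $\Lambda$ is increased. So we may take the
$i$-th value of $\Lambda$ to be $2^{z_i}\Lambda_0/u_0$, where
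$z_i\ge0$, $x_{i+1}=x_i+2j_i$, and
\begin{align*}
\text{(I)}\quad&y_{i+1}=y_i+j_i/3,&
z_{i+1}&=\max(z_i-j_i/2,\ 0,\ 2\epsilon j_i-y_i/2);\\
\text{(II)}\quad&y_{i+1}=y_i-2j_i,&
z_{i+1}&=\max(z_i-j_i/2,\ 0),\qquad j_i=j_0 .
\end{align*}
Since $R\le m^{C_0}\le\ell^{2C_0}$, we have $j_i\le2C_0x_i$. Hence
$x_{i+1}\le5C_0x_i$, and by the choice of $\epsilon$,
\begin{equation}
\label{eq:safe}
y_i\ge x_i/25\quad\Longrightarrow\quad z_{i+1}=\max(z_i-j_i/2,\ 0).
\end{equation}

Consider $\Phi_i=y_i-6z_i$. In case (I) we have
$z_{i+1}\le z_i+2\epsilon j_i$, so $\Phi$ increases by at least
$j_i/3-12\epsilon j_i\ge j_i/4$. In case (II) it increases by $j_0$
if $z_{i+1}>0$, and it never decreases by more than $2j_0$. Therefore
\begin{equation}
\label{eq:Phi}
\Phi_{i+1}-\Phi_i\ge
\begin{cases}
(x_{i+1}-x_i)/8&\text{if }z_{i+1}>0,\\
(x_{i+1}-x_i)/8-3j_0&\text{if }z_{i+1}=0.
\end{cases}
\end{equation}
It follows that $z_i=0$ infinitely often. Otherwise (\ref{eq:Phi})
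would give $y_i\ge\Phi_i\ge x_i/25$ for all large $i$, and then
(\ref{eq:safe}) would bring $z_i$ to $0$.

Let $i<k$ be consecutive indices at which $z$ vanishes. We claim that
\begin{equation}
\label{eq:gap}
y_k\ge(x_k-x_i)/8-3j_0,\qquad x_k\le100C_0^2x_i .
\end{equation}
The first inequality follows from (\ref{eq:Phi}). For the second, let
$i'$ be the first index with $x_{i'}\ge2x_i$. Then
$x_{i'}\le10C_0x_i$, so we may assume $i'<k$. We have
$z_{i'}\le\epsilon(x_{i'}-x_i)$. For $i'\le l<k$, (\ref{eq:Phi})
gives $y_l\ge(x_l-x_i)/8\ge x_l/16$, so (\ref{eq:safe}) applies.
Hence $x_{k-1}-x_{i'}\le4z_{i'}\le x_{i'}$, and
$x_k\le10C_0x_{i'}$. This proves (\ref{eq:gap}).

Suppose that $x_k\le\log s\le x_k+(x_k-x_i)/8$. Then
$s\le\ell_k^{9/8}$, and $s/\ell_k\prec u_k$ by (\ref{eq:gap}). Since
$z_k=0$, Step~1 gives $L(s)\le C_2s$ with $C_2\ge1$ bounded. Call a
number $x$ {\em good} if $L(2^x)\le C_22^x$. We have shown that the
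last ninth of the interval $[x_i,x_k+(x_k-x_i)/8]$ consists of good
numbers.

For large $X$, those of these intervals which have $x_k\le X/2$ lie
in $[0,X]$. By (\ref{eq:gap}) they cover $[x_*,X/(200C_0^2)]$, where
$x_*$ is independent of $X$. They have a subcover of multiplicity at
most $2$, so the good numbers in $[0,X]$ have measure at least
$(X/(200C_0^2)-x_*)/18$. Thus the good numbers have lower density at
least
$$\delta_G=1/(3600C_0^2).$$

\head{Proof of Theorem~\ref{theorem:main}.}
The integers $n=\lceil2C_2s\rceil$ with $\log s$ good form a set of
lower logarithmic density at least $\delta_G$. Let $n$ be a large
integer of this form. By Theorem~\ref{theorem:SK}, if $C'$ is large
enough in terms of $S$, then every $g$ with $\dist(g,1)\le n/C'$ lies
in $B(n/2)U$. Such a $g$ is within $2^{-s}$ of $B(n)$, which proves
the first assertion. If $G$ is compact, then $G=B(n/2)U$ for large
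$n$, and $C_2$ depends only on $G$.
\qed

\head{Proof of the corollaries.}
Suppose that $G$ is compact and $S$ is $C$-dense at a large $n$. By
approximating a point at distance $2e^{-n/C}$ from $g$, we find
$\gamma\in B(n)$ with $0<\dist(\gamma,g)\le3e^{-n/C}$. This proves
Corollary~\ref{cor:chebyshev}.

For Corollary~\ref{cor:exponent}, let $0<\delta'<\delta_G$. For every
large $s$ there is $\ell\in[s^{\delta'},s]$ such that $\log(2\ell)$
is good. By (\ref{eq:net}) the triple $(\ell,2C_2\ell,2C_2)$ is
admissible. Step~1 is valid for all $\nu>\nu_G$ and all small
$\epsilon$, and it gives
$L(s)=O(s^{1+(1-\delta')(\nu-1+\epsilon)})$. Points outside $U$ are
handled by Theorem~\ref{theorem:SK} as before.
\qed

\section{Construction of deep and well separated words}
\label{sec:words}
It remains to prove Lemma~\ref{lemma:depths} and
Proposition~\ref{prop:spread}. The first is a variant of the
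construction of ``steps'' in \cite{Ku}, from which we take the idea
of using higher commutators.

\head{Elkasapy's words.}
We recall from \cite{El} why $\nu_G\le\log_\phi2<3/2$. Starting from
free generators $a_0,b_0$, put $a_{n+1}=a_nb_n$ and
$b_{n+1}=a_n^{-1}b_n^{-1}$. By induction $a_n$ and $b_n$ do not
commute, so they freely generate a free group. Their length is at
most $2^n$. The order of $a_n$ is finite, because $G$ contains a
non-abelian free group. Since
$a_{n+2}=a_{n+1}a_n^{-1}a_{n+1}^{-1}a_n$, the order of $a_{n+2}$ is
at least the sum of the orders of $a_{n+1}$ and $a_n$. So the orders
grow at least as fast as the Fibonacci numbers.
\medskip

Fix $K\ge1$ and $X_0,Y_0\in\fg$ of norm at most $K$ with
$\|[X_0,Y_0]\|=3/4$.

\begin{lemma}
\label{lemma:steer}
There is $C_3=C_3(G)$ such that the following holds for every
$\theta>0$, once $n$ and $t$ are large enough in terms of $S$ and
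$\theta$. If $t\in D(n)$ and $\|X\|\le K$, then $B(C_3n)$ contains an
element $\exp(2^{-t}X')$ with $\|X'-X\|\le\theta$.
\end{lemma}

\head{Proof.}
Let $1/2\le\|W\|\le1$. The subspaces $\Ad(g)[\fg,W]$ span a non-zero
ideal, hence all of $\fg$. So the map
$(g_1,\dots,g_r)\mapsto\sum\Ad(g_i)W$ is a submersion at some point.
The differences of its values on a compact neighborhood of that point
cover a ball about $0$, and the radius of the ball can be kept fixed
when $W$ is perturbed. By compactness, and by repeating summands, we
obtain an integer $k$ and a compact set $\Omega\subset G$, depending
only on $G$, such that for all such $W$ every $X$ of norm at most $K$
is a sum of at most $k$ terms $\pm\Ad(g_i)W$ with $g_i\in\Omega$.

Now let $v=\exp(2^{-t}W)\in B(n)$ have depth $t$. Approximate the
$g_i$ by elements $\gamma_i$ of a finite subset of $\Gamma$ which
depends only on $\theta$. For large $n$ the product
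$\prod\gamma_iv^{\pm1}\gamma_i^{-1}$ lies in $B(3kn)$, and its
logarithm is $2^{-t}\bigl(\sum\pm\Ad(\gamma_i)W+O(2^{-t})\bigr)$.
\qed

\head{Proof of Lemma~\ref{lemma:depths}.}
Let $t\ge t'$ belong to $D(n)$. Use Lemma~\ref{lemma:steer} to find
$\exp(2^{-t}X')$ and $\exp(2^{-t'}Y')$ with $X',Y'$ close to
$X_0,Y_0$. The logarithm of their commutator is
$2^{-t-t'}([X',Y']+O(2^{-t'}))$. So $t+t'\in D(4C_3n)$ once $t'$
exceeds some threshold $t_1$. If $t'\le t_1$ and $t$ is large in
terms of $t_1$, apply Lemma~\ref{lemma:steer} directly, with
$\|X\|=\frac342^{-t'}$ and $\theta=2^{-t_1-3}$. Only finitely many
sums $t+t'$ remain, and they lie in $D(n)$ for large $n$. This
proves (D1).

Choose $\nu'$ with $\nu_G<\nu'<\nu$, and a word $w$ of order $p\ge2$
and length at most $p^{\nu'}/C_3$. Then
$$\log w(\exp X_1,\dots,\exp X_k)=P(X_1,\dots,X_k)+O(\max\|X_i\|^{p+1}),$$
where $P\ne0$ is homogeneous of degree $p$. There is an integer
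$a\ge0$ such that $\|P\|$ takes every value in $(0,2^{-a}]$ on tuples
of vectors of norm at most $1$. Choose tuples with
$\|P\|=\frac342^{-i}$ for $a\le i<a+p$, and approximate them using
Lemma~\ref{lemma:steer}. We find that for large $n$ and $t$,
\begin{equation}
\label{eq:dilate}
t\in D(n)\quad\Longrightarrow\quad[pt+a,pt+a+p-1]\subset D(p^{\nu'}n).
\end{equation}
Small depths lie in $D(n)$ in any case. So $[0,\ell]\subset D(n)$
implies $[0,p\ell]\subset D(p^{\nu'}n)$, and (D2) follows by
iteration.

For (D3), put $R_0=R$ and $R_{i+1}=pR_i+a$. Then
$R_i\in D(p^{i\nu'}n)$ by (\ref{eq:dilate}), and
$pR_i\le R_{i+1}\le(p+1)R_i$. For $s\in[0,JR]$, the greedy algorithm
gives a point of $(s-R,s]$ which is a sum of at most
$(p+1)(1+\log J)$ numbers $R_i$, each with $p^i\le J$. We add these
by (D1) along a balanced binary tree. The sum then lies in
$D(C(1+\log J)^CJ^{\nu'}n)\subset D(CJ^\nu n)$.
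\qed

\head{Random conjugates.}
If $v$ has depth $t$, then the map $a\mapsto ava^{-1}$ typically
contracts distances by about $2^{-t}$. It therefore shifts by $t$ the
scales at which a given set branches. We multiply together many
images of one set, with random shifts, so that different factors
mostly branch at different scales. The proof is in the spirit of
Marstrand's projection theorem and of the local entropy averages of
\cite{HoS}.

We need the following estimate. There is $\alpha=\alpha(G)>0$ such
that if $\gamma$ is distributed according to Haar measure on $U$,
then for all $F\in\End(\fg)$ and $W\in\fg$ of norm $1$, all $Y\in\fg$
and all $\delta>0$,
\begin{equation}
\label{eq:sublevel}
\PP\bigl(\|F\Ad(\gamma)W-Y\|\le\delta\bigr)\le C\delta^\alpha .
\end{equation}
Indeed, $\gamma\mapsto F\Ad(\gamma)W$ is analytic, and it is not
constant because $\fg$ is simple. By compactness one of its
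coordinates has oscillation at least $c$ on $U$. The coordinates of
$F\Ad(\gamma)W-Y$ lie in a fixed finite dimensional space of analytic
functions. In such a space the set where $|f|\le\delta\sup_U|f|$ has
measure at most $C\delta^\alpha$ in $U$ (see
\cite[Proposition~3.4]{KM}).

\begin{lemma}
\label{lemma:entropy}
Let $s$ be large, let $n,h,N\ge(\log s)^2$, and let $b\le s$ be a
positive integer. If $H(n,s)\ge h$ and $|D(n)\cap[0,s]|\ge N$, then
$$H(7bn,3s)\ge c\min(bh,N).$$
\end{lemma}

\head{Proof.}
Put $\omega=\lceil10\log s\rceil$, $Q=2^\omega$ and
$T=\lceil2/\alpha\rceil$. We measure scales in powers of $Q$. Let
$\cE$ be the set of integers $\lfloor t/\omega\rfloor\ge2T+7$ with
$t\in D(n)\cap[0,s]$. Then $\omega|\cE|\ge N/2$. For each $e\in\cE$
fix $\exp W_e\in B(n)$ with $Q^{-e-1}\le\|W_e\|\le Q^{-e}$.

\smallskip
{\em Cells.} Let $A\subset B(n)\cap U$ be $2^{-s}$-separated, with
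$|A|\ge2^h$. Regard $A$, via $\Ad$ and an orthonormal basis, as a set
of $r\times r$ matrices, and take a random translate of the $Q$-adic
grid in the space of matrices. Let $j_*=\lceil s/\omega\rceil+1$.
With probability $1-O(s/Q)$, a given point is at distance at least
$Q^{-j-1}$ from the boundary of its cube of side $Q^{-j}$ for all
$1\le j\le j_*$. Fix a translate for which at least half of $A$ has
this property, and discard the rest of $A$.

For $a\in A$ and $j\ge1$, let $[a]_j$ be the set of points of $A$ in
the same cube of side $Q^{-j}$ as $a$. For $j\le0$ let $[a]_j=A$.
These cells are single points for $j\ge j_*$. For every integer $j$,
\begin{equation}
\label{eq:cells}
\begin{aligned}
\|\Ad a-\Ad a'\|&\le CQ^{-j}&&\text{if }[a]_j=[a']_j,\\
\|\Ad a-\Ad a'\|&\ge Q^{-j-1}&&\text{if }[a]_j\ne[a']_j .
\end{aligned}
\end{equation}
Let $a$ be uniformly distributed on $A$, and put
$$\iota_j(a)=\log\frac{|[a]_j|}{|[a]_{j+1}|},\qquad
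\iota'_j=\min(\iota_j,\omega),\qquad h'=\sum_j\EE\,\iota'_j .$$
Then $\iota_j=0$ unless $0\le j<j_*$, and
$h-1\le\sum_j\iota_j=\log|A|\le Cs$. Each cell splits into at most
$Q^{r^2+1}$ cells of the next level, so
$\PP(\iota_j>(r^2+2)\omega)\le1/Q$. Hence
$\EE\,\iota_j\le(r^2+2)\EE\,\iota'_j+Cs/Q$, and $h'\ge ch$.

If $h'>\omega|\cE|$, then $\log|A|\ge N/2$ and there is nothing to
prove. Otherwise we may decrease $b$ so that
\begin{equation}
\label{eq:room}
bh'\le\omega|\cE|,
\end{equation}
while $bh'$ is still at least $c$ times the original value of
$\min(bh,N)$. It suffices to prove that $H(7bn,3s)\ge cbh'$.

\smallskip
{\em The words.} Choose independent random variables
$e_i,\beta_i,\gamma_i$, for $1\le i\le b$, as follows. The $e_i$ are
uniform on $\cE$. Each $\beta_i$ and $\gamma_i$ is obtained from a
Haar distributed point of $U$ by moving it a distance at most
$Q^{-T}$ to a point of $B(n)$. This is possible by
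Theorem~\ref{theorem:SK}, as $n\ge(\log s)^2$. For these elements the
event in (\ref{eq:sublevel}) with $\delta=Q^{-T}$ has probability at
most $CQ^{-2}\le1/(2Q)$.

For ${\bf a}=(a_1,\dots,a_b)\in A^b$ put
$$X_i({\bf a})=\Ad(\gamma_ia_i\beta_i)W_{e_i},\qquad
Z({\bf a})=\log\bigl(\exp X_1({\bf a})\cdots\exp X_b({\bf a})\bigr).$$
We have $\sum\|X_i\|\le Q^{-2T-6}$, so $Z$ is well defined, and
$\exp Z({\bf a})\in B(7bn)\cap U$. In this range the derivative of
$\log(\exp X_1\cdots\exp X_b)$ with respect to each $X_i$ differs
from the identity by $O(Q^{-2T-6})$. Writing
$\Delta_i=X_i({\bf a})-X_i({\bf a}')$, we get
\begin{equation}
\label{eq:linear}
\Bigl\|Z({\bf a})-Z({\bf a}')-\sum\Delta_i\Bigr\|\le
CQ^{-2T-6}\sum\|\Delta_i\| .
\end{equation}

Fix the $e_i$ for the moment. Let $\cF_j$ be the partition of $A^b$
according to the cells $[a_i]_{j-e_i}$, $1\le i\le b$. Let
${\bf a},{\bf a}'$ lie in one atom of $\cF_j$. Then
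$\|\Delta_i\|\le CQ^{-j}$ for all $i$ by (\ref{eq:cells}), so
\begin{equation}
\label{eq:near}
\|Z({\bf a})-Z({\bf a}')\|\le Q^{1-j}.
\end{equation}
Suppose further that they lie in different atoms of $\cF_{j+1}$. Then
$\|\Ad a_i-\Ad a'_i\|\,\|W_{e_i}\|\ge Q^{-j-3}$ for some $i$. By
(\ref{eq:sublevel}) for $\beta_i$, the vector
$V=(\Ad a_i-\Ad a'_i)\Ad(\beta_i)W_{e_i}$ has norm at least
$Q^{-j-T-3}$, except with probability $1/(2Q)$. We have
$\Delta_i=\Ad(\gamma_i)V$, and the other $\Delta_l$ do not involve
$\gamma_i$. So by (\ref{eq:sublevel}) for $\gamma_i$, we have
$\|\sum_l\Delta_l\|\ge Q^{-j-2T-3}$, except with a further
probability $1/(2Q)$. The right side of (\ref{eq:linear}) is at most
$Q^{-j-2T-5}$. Hence
\begin{equation}
\label{eq:far}
\PP\bigl(\|Z({\bf a})-Z({\bf a}')\|\le Q^{-j-2T-4}\bigr)\le1/Q .
\end{equation}

\smallskip
{\em Entropy.} Take an independent random translate of the $Q$-adic
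grid in $\fg$, the translation being uniform in a cube of side $Q^2$.
For $j\ge-2$ let $Z_j$ be the cube of side $Q^{-j}$ containing $Z$.
Put $T'=2T+5$. We write ${\sf H}$ for Shannon entropy with respect to
the uniform distribution of ${\bf a}$, all other choices being fixed.

Fix ${\bf a}$ and the $e_i$, and consider the proportion of those
${\bf a}'$ in the $\cF_j$-atom of ${\bf a}$ which have
$Z_{j+T'}({\bf a}')=Z_{j+T'}({\bf a})$. By (\ref{eq:far}) its
expectation is at most $2^{-I_j}+2^{-\omega}$, where
$I_j=\sum_i\iota_{j-e_i}(a_i)$. Jensen's inequality gives
\begin{equation}
\label{eq:jensen}
\EE\,{\sf H}(Z_{j+T'}\,|\,\cF_j)\ge
\EE\bigl[-\log(2^{-I_j}+2^{-\omega})\bigr]\ge
\tfrac12\EE\min(I_j,\omega)-2/Q .
\end{equation}
Here the expectations are over all the random choices. The second
inequality holds because $I\mapsto-\log(2^{-I}+2^{-\omega})$ is
concave and increasing, is at least $-2/Q$ at $0$, and equals
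$\omega-1$ at $\omega$.

The variable $I'_j=\sum_i\iota'_{j-e_i}(a_i)\le I_j$ is a sum of
independent terms with values in $[0,\omega]$. By (\ref{eq:room}) its
mean $\mu_j$ is at most $bh'/|\cE|\le\omega$. Thus
$\EE(I'_j)^2\le\omega\mu_j+\mu_j^2\le2\omega\mu_j$. Since
$\min(x,\omega)\ge x-x^2/(4\omega)$, we obtain
$\EE\min(I_j,\omega)\ge\mu_j/2$. Put $j_1=j_*+\max\cE$. Then
$\sum_{j=0}^{j_1}\mu_j=bh'$, and (\ref{eq:jensen}) gives
\begin{equation}
\label{eq:lower}
\sum_{j=0}^{j_1}\EE\,{\sf H}(Z_{j+T'}\,|\,\cF_j)\ge bh'/4-1 .
\end{equation}

On the other hand,
$${\sf H}(Z_{j+T'}\,|\,\cF_j)\le
{\sf H}(Z_{j+T'})-{\sf H}(Z_{j-2})+{\sf H}(Z_{j-2}\,|\,\cF_j).$$
By (\ref{eq:near}), the image of an atom of $\cF_j$ meets at most
$2^r$ cubes of side $Q^{2-j}$, and it meets more than one with
probability at most $r/Q$. So the last term has expectation at most
$r^2/Q$. Summing over $j$ and using (\ref{eq:lower}), we find that
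for some outcome of the random choices,
$$(T'+2)\,{\sf H}(Z_{j_1+T'})\ge bh'/4-2 .$$
Since $bh'$ is large, $Z(A^b)$ meets at least $2^{cbh'}$ pairwise
non-adjacent cubes of side $Q^{-j_1-T'}\ge2^{-2s-C\omega}$. This
gives a $2^{-3s}$-separated subset of $B(7bn)\cap U$ of the required
size.
\qed

\head{Proof of Proposition~\ref{prop:spread}.}
Put $q=\lceil1/\epsilon\rceil$, $b=\lceil(s/h)^{1/q}\rceil$ and
$N_i=\min(b^ih,s)$, so that $N_0=h$ and $N_q=s$. Define $n_0=n$ and
$n_i=7b(n_{i-1}+\lambda N_i)$. We claim that
$$H(n_i,3^is)\ge cN_i\qquad\text{for }0\le i\le q .$$
For $i=0$ this is a hypothesis. To pass from $i-1$ to $i$, apply
Lemma~\ref{lemma:entropy} at the scale $3^{i-1}s$ to the ball of
radius $n_{i-1}+\lambda N_i$. By (\ref{eq:supply}) this ball contains
elements of at least $N_i/4$ different depths in $[0,s]$, and
$bN_{i-1}\ge N_i$. As $q$ is bounded, the claim follows.

Finally $b^q\prec s/h$, so
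$$n_q\prec b^q(n+b\lambda h)\prec
s\left(\frac nh+\lambda\Bigl(\frac sh\Bigr)^\epsilon\right).$$
The proposition holds with $C_1=3^q$ and $\kappa=\min(c,1)/C_1$.
\qed

\end{document}
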